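\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=25mm,vmargin=30mm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand\diag{\operatorname{diag}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\gr{\operatorname{gr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\fin{\mathrm{fin}}
\newcommand\GL{\mathrm{GL}}
\newcommand\OO{\mathrm{O}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\Mat{\mathrm{M}}
\newcommand\A{\mathbb{A}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\g{\mathfrak{g}}
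\newcommand\h{\mathfrak{h}}
\newcommand\n{\mathfrak{n}}
\newcommand\p{\mathfrak{p}}
\newcommand\oo{\mathfrak{o}}
\newcommand\cA{\mathcal{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\1{\mathbf{1}}

\title{Theta lifting and singular automorphic forms on symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the space of singular automorphic forms on symplectic and metaplectic groups over a number field.
Every such form is a finite sum of absolutely convergent theta lifts from orthogonal groups, and each graded piece of the rank filtration is an explicit sum of coinvariants of Weil representations.
No holomorphy, square-integrability, or unitarity is assumed.
This extends results of Resnikoff, Freitag, and Howe on holomorphic forms, and of Howe and J.-S.~Li on unitary automorphic representations.
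\end{abstract}

\maketitle

\section{Introduction}

A Siegel modular form of degree $n$ is called singular if only degenerate matrices occur in its Fourier expansion.
Theta series of quadratic forms in fewer than $n$ variables have this property, and it is a classical principle that they should account for all singular forms.
For holomorphic forms of level one, this came out of the work of Resnikoff \cite{res} and Freitag \cite{fre1}.
Howe \cite{howe1} then interpreted singularity through his notion of rank for unitary representations \cite{howe2} and treated holomorphic forms of arbitrary level.
An explicit account of the holomorphic theory is given in Freitag's book \cite{fre2}.

The principle makes sense for arbitrary automorphic forms, and the basic problem is to establish it in this generality and to find the relations among the theta lifts.
Let $F$ be a number field with ad\`ele ring $\A$, and let $\cA(G)$ be the space of automorphic forms on the metaplectic double cover $G(\A)$ of $\Sp_{2n}(\A)$.
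We do not require the forms to be genuine, so that those on $\Sp_{2n}(\A)$ are included.
Each $f \in \cA(G)$ has Fourier coefficients $f_\beta$ along the Siegel parabolic subgroup, indexed by $\beta \in \Sym_n(F)$, and we obtain a filtration by submodules
\[
 \cA_m = \{ f \in \cA(G) \mid f_\beta = 0 \text{ whenever } \operatorname{rank} \beta > m \}.
\]
The singular forms are the elements of $\cA_{n-1}$.
If $V$ is a quadratic space of dimension $m$, $\varphi$ is a vector in the Weil representation $\omega_V$, and $\xi$ is an automorphic form on $\OO(V)$, then the theta lift
\[
 \theta(\varphi,\xi)(g) = \int_{\OO(V)(F) \backslash \OO(V)(\A)} \theta(g,h;\varphi) \xi(h) \, dh
\]
has no Fourier coefficient of rank greater than $m$, provided that it converges.

Outside the holomorphic case, the known results concern unitary representations.
Howe \cite{howe2} and Li \cite{li1} classified the irreducible unitary representations of low rank over local fields.
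Kudla and Rallis \cite{kr} studied the automorphic realizations of the lift of the trivial representation.
The most general global result is due to Li \cite{li3}: for $m<n$ and an irreducible unitary representation $\sigma$ of $\OO(V)(\A)$ with abstract theta lift $\theta(\sigma)$, the multiplicities in the discrete spectrum and in the space of automorphic forms satisfy
\[
 m_{\mathrm{disc}}(\sigma) \le m_{\mathrm{disc}}(\theta(\sigma)) \le m(\theta(\sigma)) \le m(\sigma).
\]
Inequalities of this type underlie the multiplicity formulas in \cite{gi,cz}.
However, irreducible unitary subrepresentations span only a small part of $\cA_{n-1}$.
For example, when $n \ge 3$, every Laurent coefficient of the Epstein zeta function on $\Sp_{2n}(\Z) \backslash \Sp_{2n}(\R)$ is singular, and the module it generates is in general neither unitary nor semisimple.
To our knowledge, a description of the whole space has not been available.
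We prove the following (Theorems \ref{t:fourier} and \ref{t:lift} are more precise).

\begin{thm}
\label{t:intro}
For $0 \le m < n$, there is an equivariant isomorphism
\[
 \cA_m / \cA_{m-1} \cong \bigoplus_V \bigl( \omega_V \otimes \cA(\OO(V)) \bigr)_{\OO(V)(\A)},
\]
where $V$ runs over isometry classes of $m$-dimensional quadratic spaces over $F$.
Moreover, every singular automorphic form on $G(\A)$ is a finite sum of absolutely convergent theta lifts $\theta(\varphi,\xi)$ from orthogonal groups $\OO(V)$ with $\dim V < n$.
\end{thm}

Thus, modulo forms of smaller rank, the only relations among theta lifts are those imposed by the invariance of the integral.
In classical terms, the real-analytic singular Siegel modular forms of level one are governed by Maass forms on the orthogonal groups of even unimodular lattices of arbitrary signature (Corollary \ref{c:classical}).

Let us explain how the theorem is proved.
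As in \cite{howe1,kr,li3}, a Fourier coefficient of top rank gives a function on $\OO(V)(\A)$, and hence an equivariant function
\[
 \kappa_f : X \longrightarrow \{ \text{automorphic forms on } \OO(V) \}
\]
on the set $X$ of $n$-tuples which span $V$.
If $f$ is a theta lift, then $\kappa_f$ is an orbital integral of a Schwartz function on $V^n$.
The difficulty is to prove this for an arbitrary $f$, since it requires exact control of $\kappa_f$ near the boundary of $X$, where $\OO(V)$ need not act properly.
We single out two local properties of $f \mapsto \kappa_f$ and call any map with these properties a Kirillov map.
The main step is then the following local statement (see Proposition \ref{p:key}).

\begin{prop}
If $m<n$, then orbital integration identifies the big theta lift $\Theta(\sigma)$ with the largest space of functions on $X$ arising from Kirillov maps with values in $\sigma$.
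\end{prop}

Over a $p$-adic field, an induction on $m$ reduces this to spherical vectors, which we handle by a maximal lattice argument going back to Freitag \cite{fre1}.
Over an archimedean field, we show that $\Theta(\sigma)$ has no extension by a module of smaller rank.
This rests on the flatness of the moment map, as in the work of Loke and Ma \cite{lm}, and on a codimension estimate which holds precisely when $m<n$.

It remains to realize every element of the coinvariants by a convergent integral.
Following the regularizations of Kudla--Rallis \cite{kr} and Ichino \cite{ichino}, we apply to $\varphi$ a Hecke operator which makes the theta function rapidly decreasing.
This operator need not be invertible on $\cA(\OO(V))$, but we deduce from Franke's theorem \cite{franke} that it is surjective, which is enough.

\subsection*{Notation}

Representations of $p$-adic groups are smooth.
Representations of real groups are smooth Fr\'echet representations of moderate growth.
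Such a representation $\sigma$ is called Casselman--Wallach if its space $\sigma_\fin$ of vectors finite under a maximal compact subgroup is a Harish-Chandra module, that is, admissible and of finite length (see \cite{wallach}).
Gothic letters denote complexified Lie algebras, and $S(\g)$, $U(\g)$, $Z(\g)$ are the symmetric algebra, the enveloping algebra, and its center.
We write $\1_Y$ for the characteristic function of a set $Y$.

\section{Weil representations}

In this section, we fix our conventions for the local Weil representation.

\subsection{The groups}

Let $k$ be either a nonarchimedean local field of characteristic zero or a finite product of copies of $\R$ and $\C$.
Let $\psi$ be a unitary character of $k$ which is nontrivial on each factor.
Let $G$ be the metaplectic double cover of $\Sp_{2n}(k)$.
Unipotent subgroups lift uniquely to $G$.
The Siegel parabolic subgroup is $P = MN$, where
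\[
 N = \left\{ \mathbf{n}(b) = \begin{pmatrix} 1 & b \\ 0 & 1 \end{pmatrix} \,\middle|\, b \in \Sym_n(k) \right\}
\]
and $M$ is the inverse image of $\{ \diag(a, {}^t a^{-1}) \mid a \in \GL_n(k) \}$.
We use the same letter for an element of $M$ and its image in $\GL_n(k)$.
Let $N^-$ be the group opposite to $N$.
Let $G_r \subset G$ be the inverse image of the copy of $\Sp_{2r}(k)$ in the last $r$ pairs of coordinates, and let $w \in G_1$ be a lift of the standard Weyl element.
Then $P$ and $w$ generate $G$.

Let $V$ be a free $k$-module of rank $m$ with a nondegenerate symmetric bilinear form $(\cdot,\cdot)$, and put $H = \OO(V)$.
We write
\[
 q(y) = \tfrac{1}{2} (y,y) \quad (y \in V), \qquad
 Q(x) = \tfrac{1}{2} ((x_i,x_j))_{i,j} \quad (x \in V^r).
\]
Let $X_r \subset V^r$ be the set of $r$-tuples which span $V$, and put $X = X_n$.
For $r \ge m$, this is an open dense $\GL_r(k)$-orbit on which $H$ acts freely and properly.
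By Witt's theorem, the fibers of $Q$ on $X_r$ are the $H$-orbits.

\subsection{Theta lifts}

The Weil representation $\omega$ of $G \times H$ on the Schwartz space $\cS(V^n)$ satisfies
\begin{equation}
\label{eq:weil}
\begin{gathered}
 \omega(h) \varphi(x) = \varphi(h^{-1}x), \qquad
 \omega(a) \varphi(x) = \chi(a) \varphi(xa), \\
 \omega(\mathbf{n}(b)) \varphi(x) = \psi(\tr bQ(x)) \varphi(x),
\end{gathered}
\end{equation}
where $\chi$ is a character of $M$ which has absolute value $|{\det}|^{m/2}$ and is trivial on unipotent subgroups.
The group $G_r$ acts through its own Weil representation in the last $r$ variables.
In particular, $w$ acts by a constant multiple $\cF$ of the Fourier transform in $x_n$.
We also use \eqref{eq:weil} to let $P \times H$ act on functions on $X$.

If $k$ is archimedean, we fix compatible maximal compact subgroups $K \subset G$ and $K_H \subset H$, and let $\cS_0(V^n)$ be the Fock space, consisting of polynomials times the Gaussian.
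Otherwise we put $\cS_0(V^n) = \cS(V^n)$.
For a representation $\sigma$ of $H$, we define
\[
 \Theta(\sigma) =
 \begin{cases}
  (\cS_0(V^n) \otimes \sigma)_H & \text{if $k$ is nonarchimedean;} \\
  (\cS_0(V^n) \otimes \sigma_\fin)_{\h, K_H} & \text{if $k$ is archimedean.}
 \end{cases}
\]
For irreducible $\sigma$, this is the big theta lift of the contragredient of $\sigma$.
In the archimedean case, we will use the following known facts.
\begin{itemize}
\item[(A1)]
Let $Z_H$ be the algebra of invariants of the complexification of $H$ in $U(\h)$, over which $Z(\h)$ is finite.
Then $\omega(Z(\g)) = \omega(Z_H)$ as algebras of differential operators on $V^n$ \cite{howe3}.
\item[(A2)]
If $\sigma$ is irreducible and admissible, then $\Theta(\sigma)$ is a Harish-Chandra module \cite[Theorem 2.1]{howe4}.
\item[(A3)]
If $m \le n$ and $\sigma$ is irreducible and unitarizable, then $\Theta(\sigma)$ is irreducible \cite[Theorem A]{lm}.
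\end{itemize}

\section{Statement of the main theorems}

In this section, we give the precise form of Theorem \ref{t:intro}.

\subsection{Setup}

Let $F$ be a number field and $\psi$ a nontrivial character of $F \backslash \A$.
We treat $F_\infty = F \otimes_\Q \R$ as a single place $\infty$.
We regard $G(F) = \Sp_{2n}(F)$ as a subgroup of the double cover $G(\A)$.
Automorphic forms are $K$-finite, $Z(\g)$-finite, and of moderate growth.
For $f \in \cA(G)$ and $\beta \in \Sym_n(F)$, put
\[
 f_\beta(g) = \int_{\Sym_n(F) \backslash \Sym_n(\A)} f(\mathbf{n}(b) g) \psi(- \tr b\beta) \, db.
\]

Let $V$ be a quadratic space over $F$ of dimension $m<n$ and put $H = \OO(V)$.
Fix an orthogonal basis $e = (e_1, \dots, e_m)$ of $V$ and put
\[
 x_V = (e_1, \dots, e_m, 0, \dots, 0) \in X(F), \qquad \beta_V = Q(x_V).
\]
For a finite place $v$, let $L_v$ be the lattice spanned by $e$ and $H_{L_v}$ its stabilizer in $H_v$.
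We normalize Haar measures so that $\vol(H_{L_v}) = 1$.
We define $K_H$ by a majorant which is diagonal in the basis $e$.
Let $\omega_V = \bigotimes'_v \cS_0(V_v^n)$, and put
\[
 \Theta_V = (\omega_V \otimes \cA(H))_{H(\A)},
\]
where the coinvariants at $\infty$ are taken with respect to $(\h,K_H)$.
Finally, put
\[
 \theta(g,h;\varphi) = \sum_{x \in V^n(F)} \omega(g) \varphi(h^{-1} x).
\]

\subsection{Description of singular forms}

The first theorem describes the Fourier coefficients of top rank, and the second shows that all possibilities occur.

\begin{thm}
\label{t:fourier}
Let $m<n$ and $f \in \cA_m$.
For each $m$-dimensional quadratic space $V$, there is a unique element $T_V(f) \in \Theta_V$ whose representatives $\sum_i \varphi_i \otimes \xi_i$ satisfy
\begin{equation}
\label{eq:main}
 f_{\beta_V}(g) = \sum_i \int_{H(\A)} \omega(g) \varphi_i(h^{-1} x_V) \xi_i(h) \, dh \qquad (g \in G(\A)).
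\end{equation}
The map $T_V$ is equivariant, and $T_V(f) = 0$ for all but finitely many isometry classes of $V$.
\end{thm}

\begin{thm}
\label{t:lift}
Let $\dim V = m<n$.
Every $\Phi \in \Theta_V$ has a representative $\sum_i \varphi_i \otimes \xi_i$ such that the integrals $\theta(\varphi_i,\xi_i)$ converge absolutely and their sum $f$ belongs to $\cA_m$.
It satisfies $T_V(f) = \Phi$, and $T_{V'}(f) = 0$ for every $m$-dimensional $V' \not\cong V$.
\end{thm}

Every $\beta$ of rank $m$ is of the form ${}^t a \beta_V a$ for some $V$ and $a \in \GL_n(F)$, and then $f_\beta(g) = f_{\beta_V}(ag)$.
Hence the two theorems give an exact sequence
\[
 0 \longrightarrow \cA_{m-1} \longrightarrow \cA_m \xrightarrow{\ (T_V)_V\ } \bigoplus_V \Theta_V \longrightarrow 0,
\]
where $\cA_{-1} = 0$.
The last assertion of Theorem \ref{t:intro} follows by induction on $m$.

For $l \in \Z$, let $\mathcal{M}_l(n,m)$ be the space of smooth functions on the Siegel upper half space of degree $n$ which transform with weight $l$ under $\Sp_{2n}(\Z)$, lift to automorphic forms on $\Sp_{2n}(\R)$, and have no Fourier coefficient of rank greater than $m$.
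For a lattice $L$, let $\mathcal{M}(L)$ be the space of automorphic forms on $\OO(L) \backslash \OO(L \otimes \R)$ which are right invariant under a fixed maximal compact subgroup.

\begin{cor}
\label{c:classical}
For $0 \le m<n$, we have
\[
 \mathcal{M}_l(n,m) / \mathcal{M}_l(n,m-1) \cong \bigoplus_L \mathcal{M}(L),
\]
where $L$ runs over isometry classes of even unimodular lattices of signature $(\frac{m}{2} + l, \frac{m}{2} - l)$.
In particular, $\mathcal{M}_l(n,n-1) \ne 0$ if and only if $l \equiv 0 \bmod 4$ and $2|l| < n$.
\end{cor}

\section{Kirillov maps}

In this section, we return to the local setting and formulate the result on which Theorem \ref{t:fourier} depends.
From now on we always assume that $m<n$.

\subsection{Definition}

For a representation $\sigma$ of $H$, let $C^\infty(X,\sigma)^H$ be the space of smooth functions $\kappa : X \to \sigma$ such that $\kappa(hx) = \sigma(h) \kappa(x)$.
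Let $\pi$ be a representation of $G$.
A \emph{Kirillov map} on $\pi$ with values in $\sigma$ is a linear map $f \mapsto \kappa_f$ from $\pi$ to $C^\infty(X,\sigma)^H$ such that
\begin{itemize}
\item[(K1)] $\kappa_{pf} = \omega(p) \kappa_f$ for $p \in P$;
\item[(K2)] $\kappa_{wf}(x',\cdot) = \cF \kappa_f(x',\cdot)$ for $x' \in X_{n-1}$.
\end{itemize}
If $k$ is archimedean, we also require $f \mapsto \kappa_f(x)$ to be continuous for each $x$.

Condition (K2) makes sense because (K1) forces $y \mapsto \kappa_f(x',y)$ to be a Schwartz function on $V$.
Indeed, since $x'$ spans $V$, translations in $y$ and multiplications by characters of $y$ are induced by unipotent subgroups of $P$ acting on $f$.
In the nonarchimedean case, the claim follows from the smoothness of $f$.
In the archimedean case, moderate growth bounds any seminorm of $\kappa_f(x',y)$ by a multiple of $(1+|y|)^A$ with $A$ independent of $f$, and we apply this bound to the derivatives of $f$.

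\begin{lem}
\label{l:kernel}
The kernel of a Kirillov map is $G$-stable.
If $k$ is archimedean, then $\kappa_{Yf} = \omega(Y) \kappa_f$ for all $Y \in U(\g)$.
\end{lem}

\begin{proof}
The kernel is $P$-stable by (K1).
It is $w$-stable by (K2), since $X_{n-1} \times V$ is dense in $X$.
For the same reasons, the formula for $\kappa_{Yf}$ holds on the Lie algebra of $P$ and on that of $w^{-1} (N \cap G_1) w$, and these generate $\g$.
\end{proof}

Applying the lemma to the direct sum of two Kirillov maps $\kappa, \kappa'$ with values in $\sigma$, we find that
\begin{equation}
\label{eq:rigid}
 \kappa_f = \kappa'_{f'} \ \Longrightarrow \ \kappa_{gf} = \kappa'_{gf'} \quad \text{for all } g \in G.
\end{equation}
This is a smooth counterpart of Howe's observation \cite{howe2} that unitary representations of low rank are determined by their restrictions to parabolic subgroups.

\subsection{A key proposition}

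For a Schwartz function $\Phi : V^n \to \sigma$, put
\[
 I(\Phi)(x) = \int_H \sigma(h) \Phi(h^{-1} x) \, dh \qquad (x \in X).
\]
The integral converges because $x$ spans $V$, so that the norm of $h$ is bounded by a multiple of that of $h^{-1}x$.
By \eqref{eq:weil} and Fubini's theorem, $I$ is a Kirillov map on $\cS(V^n,\sigma)$.
It is invariant under the diagonal action of $H$, and so induces a map
\[
 I : \Theta(\sigma) \longrightarrow C^\infty(X,\sigma)^H.
\]

\begin{prop}
\label{p:key}
Let $\pi$ and $\sigma$ be representations of $G$ and $H$, assumed to be Casselman--Wallach if $k$ is archimedean.
\begin{itemize}
\item[(i)] The map $I$ is injective on $\Theta(\sigma)$.
\item[(ii)] Let $\kappa$ be a Kirillov map on $\pi$ with values in $\sigma$.
Let $f \in \pi$, assumed to be $K$-finite if $k$ is archimedean.
Then $\kappa_f \in I(\Theta(\sigma))$.
\end{itemize}
\end{prop}

This is trivial for $m=0$, so we assume that $m \ge 1$ in its proof.

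\section{Proof of Proposition \ref{p:key}: the nonarchimedean case}

In this section, $k$ is nonarchimedean with ring of integers $\oo$.
Rescaling $\psi$ and the form on $V$ in opposite ways does not change $\omega$, so we may assume that $\psi$ has conductor $\oo$.
Let $\cK(\sigma)$ be the sum of the images of all Kirillov maps with values in $\sigma$.
By \eqref{eq:rigid}, it is a representation of $G$ on which the inclusion is a Kirillov map.
We must show that $I : \Theta(\sigma) \to \cK(\sigma)$ is bijective.

\subsection{Spherical vectors}

Let $K_0$ be the subgroup of $G$ generated by $N(\oo)$ and $N^-(\oo)$.
It is compact and open, and maps onto $\Sp_{2n}(\oo)$.
We call a lattice $L \subset V$ unimodular if $q(L) \subset \oo$ and $L$ equals its dual $L^*$.
Such lattices are maximal, so they form at most one $H$-orbit \cite[Theorem 91:2]{omeara}.
If $L$ is unimodular, then $\1_{L^n}$ is fixed by $N(\oo)$ and is an eigenfunction of the Fourier transform, so it is fixed by $K_0$.

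\begin{lem}
\label{l:spherical}
If $V$ has no unimodular lattice, then $\Theta(\sigma)^{K_0} = \cK(\sigma)^{K_0} = 0$.
Otherwise, let $L$ be a unimodular lattice, let $x_L \in X$ span $L$, and assume that $\vol(H_L) = 1$.
Then the three maps
\[
 \sigma^{H_L} \xrightarrow{\ \xi \mapsto \1_{L^n} \otimes \xi\ } \Theta(\sigma)^{K_0} \xrightarrow{\ I\ } \cK(\sigma)^{K_0} \xrightarrow{\ \kappa \mapsto \kappa(x_L)\ } \sigma^{H_L}
\]
are bijective, and their composite is the identity.
Moreover, $\cS(V^n)^{K_0}$ is spanned by the $H$-translates of $\1_{L^n}$.
\end{lem}

\begin{proof}
Let $\kappa \in \cK(\sigma)^{K_0}$ be nonzero.
Two elements of $X$ spanning the same lattice differ by $\GL_n(\oo)$.
Hence the vanishing of $\kappa(x)$ depends only on the lattice $\Lambda$ spanned by $x$.
By $N(\oo)$-invariance, $\kappa(x) \ne 0$ implies $q(\Lambda) \subset \oo$, and so $\Lambda \subset \Lambda^*$.
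We may therefore choose a maximal $\Lambda$ at which $\kappa$ does not vanish.
Since $m<n$, it is spanned by some $x' \in X_{n-1}$.
By maximality, the nonzero function $\kappa(x',\cdot)$ is supported on $\Lambda$.
So is its Fourier transform, by (K2) and $K_0$-invariance.
Thus $\kappa(x',\cdot)$ is invariant under translation by $\Lambda^*$, which forces $\Lambda^* = \Lambda$.

It follows that $\cK(\sigma)^{K_0} = 0$ if there is no unimodular lattice, and that evaluation at $x_L$ is injective otherwise.
In the latter case, $\chi$ is trivial on $M \cap K_0$ since this group fixes $\1_{L^n}$.
As $H_L x_L \subset x_L \GL_n(\oo)$, the value $\kappa(x_L)$ lies in $\sigma^{H_L}$.
The composite of the three maps is the identity, because $h^{-1} L \subset L$ only if $h \in H_L$.

Now take $\sigma = C_c^\infty(H)$.
Then $\Theta(\sigma) = \cS(V^n)$, and $I$ is injective since $X$ is dense in $V^n$.
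Hence the lemma holds for this $\sigma$, and shows that $\cS(V^n)^{K_0}$ is spanned by the functions $\1_{L^n}$ with $L$ unimodular.
For general $\sigma$, the space $\Theta(\sigma)^{K_0}$ is the image of $\cS(V^n)^{K_0} \otimes \sigma$.
So it vanishes in the first case, and the first map is surjective in the second case.
\end{proof}

\subsection{Inductive step}

Put $Z = \{ \mathbf{n}(\diag(t,0,\dots,0)) \mid t \in k \}$.
For $c \in k^\times$, we write $\pi \mapsto \pi_c$ for the exact functor of coinvariants with respect to the character $t \mapsto \psi(ct)$ of $Z$.

\begin{lem}
\label{l:jacobi}
Assume that Proposition \ref{p:key} holds for $(m-1,n-1)$.
Then $I$ induces a bijection $\Theta(\sigma)_c \to \cK(\sigma)_c$ for every $c \in k^\times$.
\end{lem}

\begin{proof}
A function $\kappa \in \cK(\sigma)$ has zero image in $\cK(\sigma)_c$ if and only if it vanishes whenever $q(x_1)$ lies in some neighborhood of $c$.
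Since $\kappa$ is invariant under multiplication of $x_1$ by scalars close to $1$, this is equivalent to its vanishing on $\{ q(x_1) = c \}$.
Similarly, $\cS(V^n)_c$ is the Schwartz space of $\{ q(x_1) = c \}$.
If $V$ does not represent $c$, then both sides in the lemma are zero.

Suppose that $q(u) = c$, and write $V = ku \oplus V'$ with $V' = u^\perp$.
We mark with a prime the objects attached to $V'$ and $G_{n-1}$.
By Witt's theorem, $\cK(\sigma)_c$ is identified with the space of restrictions $\kappa(u,\cdot)$.
These are functions of $(t,x') \in (ku)^{n-1} \times X'$.
The Heisenberg group with center $Z$ acts on them by translations in $t$ and multiplications by characters of $t$.
It acts smoothly, so $\kappa(u,\cdot)$ lies in $\cS((ku)^{n-1}) \otimes C^\infty(X',\sigma)^{H'}$.
Since its action on the first factor is irreducible, we have
\[
 \cK(\sigma)_c = \cS((ku)^{n-1}) \otimes \pi'
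\]
for a subspace $\pi'$ of $C^\infty(X',\sigma)^{H'}$.
Moreover, $G_{n-1}$ acts by the tensor product of the Weil representation attached to the line $ku$ and a representation on $\pi'$.

The Weil representation attached to $V$ is the tensor product of those attached to $ku$ and $V'$.
Also, $(u,x_2,\dots,x_{n-1})$ spans $V$ whenever the projections of $x_2,\dots,x_{n-1}$ span $V'$.
Hence (K1) and (K2) for $\cK(\sigma)$ imply (K1) and (K2) for the inclusion of $\pi'$, and so $\pi' \subset \cK'(\sigma)$.

On the other hand, $\cS(V^n)_c$ is compactly induced from the representation $\cS(V^{n-1})$ of $H'$.
As $H$ and $H'$ are unimodular, the map $\Phi \mapsto \int_{H' \backslash H} \sigma(h) \Phi(h^{-1}(u,\cdot)) \, dh$ gives an isomorphism
\[
 \Theta(\sigma)_c \cong \cS((ku)^{n-1}) \otimes \Theta'(\sigma).
\]
By integration in stages, it identifies the composite
\[
 \Theta(\sigma)_c \longrightarrow \cK(\sigma)_c \hookrightarrow \cS((ku)^{n-1}) \otimes \cK'(\sigma)
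\]
with $1 \otimes I'$.
This is bijective by assumption, and hence so is the first arrow.
\end{proof}

We now argue by induction on $m$.
By Lemma \ref{l:jacobi}, the kernel and the cokernel of $I$ have no coinvariants for nontrivial characters of $Z$, so $Z$ acts trivially on them.
The groups $N$ and $N^-$ are generated by conjugates of $Z$, so $K_0$ also acts trivially.
But Lemma \ref{l:spherical} shows that the kernel and the cokernel have no nonzero $K_0$-fixed vectors.
Hence both vanish.

\section{Proof of Proposition \ref{p:key}: the archimedean case}

In this section, $k$ is archimedean.
We first prove the proposition up to modules of smaller rank, and then remove this ambiguity.

\subsection{Small modules}

We identify $S(\n)$ with the polynomial functions on the real vector space $\Sym_n(k)$, through the characters $\mathbf{n}(b) \mapsto \psi(\tr b\beta)$.
Let $d \in S(\n)$ be the polynomial
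\[
 d(\beta) = \mathrm{N}_{k/\R} \bigl( \det (\beta_{ij})_{1 \le i,j \le m} \bigr).
\]
We call a $\g$-module \emph{small} if it is annihilated by a power of $d$.
This property is stable under subquotients and extensions.
On functions on $X$, the element $d$ acts by multiplication by $d(Q(x))$, which is nonzero on a dense set.
Hence the image of a Kirillov map contains no nonzero small submodule.

Put $\bar{\Theta}(\sigma) = I(\Theta(\sigma))$.
By (A2) and the right exactness of $\Theta$, this is a Harish-Chandra module for every Casselman--Wallach representation $\sigma$.

\begin{lem}
\label{l:compare}
Let $\kappa$ be as in Proposition \ref{p:key}, and let $\bar{\pi}$ be the image of $\pi_\fin$ under $\kappa$.
Then $(\bar{\pi} + \bar{\Theta}(\sigma)) / \bar{\Theta}(\sigma)$ is small.
\end{lem}

\begin{proof}
Let $R$ be the quotient of $\pi \oplus \cS(V^n,\sigma)$ by the kernel of $\kappa + I$.
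By Lemma \ref{l:kernel}, it is a representation of $G$, which we view as a space of functions on $X$.
It contains the Harish-Chandra module $\bar{\pi} + \bar{\Theta}(\sigma)$ as a dense subspace, so this module is $R_\fin$.
Likewise, the closure $R_1$ of the image of $\cS(V^n,\sigma)$ satisfies $(R_1)_\fin = \bar{\Theta}(\sigma)$.

Let $\alpha \in C_c^\infty(\Sym_n(k))$ be supported in $\{ d \ne 0 \}$.
Its Fourier transform $\hat{\alpha}$ is a Schwartz function on $N$ and acts on $R$ by multiplication by $\alpha \circ Q$.
The set $Y = Q^{-1}(\operatorname{supp} \alpha)$ is contained in $X$.
It is compact modulo $H$, since $Q(X)$ is open and closed in the set of matrices of rank $m$.
Choose $c \in C_c^\infty(X)$ with $\int_H c(h^{-1}x) \, dh = 1$ on $Y$.
Then every $\kappa' \in R$ satisfies
\begin{equation}
\label{eq:cutoff}
 (\alpha \circ Q) \cdot \kappa' = I(c \cdot (\alpha \circ Q) \cdot \kappa').
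\end{equation}
Thus $\hat{\alpha}$ annihilates $R/R_1$.

Let $\rho$ be an irreducible subquotient of $R/R_1$ and $\lambda$ a nonzero continuous functional on $\rho$.
The functions $b \mapsto \lambda(g \mathbf{n}(b) f)$, for $g \in G$ and $f \in \rho$, have polynomial growth of a degree independent of $g$ and $f$.
Hence their Fourier transforms have uniformly bounded order.
We have just seen that they are supported in $\{ d = 0 \}$.
So they are annihilated by one fixed power $d^j$ \cite[Theorem 2.3.3]{hormander}.
This means that $\lambda(g d^j f) = 0$ for all $g$ and $f$, and hence $d^j \rho = 0$.
Since $R/R_1$ has finite length, it is small.
\end{proof}

\subsection{Moment maps}

Let $\p \subset \g$ and $\p_H \subset \h$ be the noncompact parts in the Cartan decompositions.
Filter $\cS_0(V^n)$ by half the degree of polynomials.
The associated graded space is a polynomial ring $\C[E]$, on which $K \times K_H$ acts linearly up to a character of $K$.
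The spaces $\p$ and $\p_H$ act on it by multiplication, through quadratic moment maps $\mu_G : E \to \p^*$ and $\mu_H : E \to \p_H^*$ (see \cite{howe4} and \cite[Appendix A]{lm}).
These data are products over the factors of $k$.
Up to nonzero constants, the factors are as follows.
\begin{itemize}
\item
If $k = \R$ and $V$ has signature $(p,q)$, then $E = \Mat_{p,n}(\C) \times \Mat_{q,n}(\C)$ and
\[
 \mu_H(A,B) = A \, {}^t B, \qquad
 \mu_G(A,B) = \begin{pmatrix} 0 & {}^t\!A A \\ {}^t B B & 0 \end{pmatrix}.
\]
\item
If $k = \C$, then $E = \Mat_{m,2n}(\C)$ and
\[
 \mu_H(A) = A J \, {}^t\!A, \qquad \mu_G(A) = J \, {}^t\!A A.
\]
Here $J$ is the standard alternating matrix, and $\p$ projects isomorphically to each factor of $\g = \mathfrak{sp}_{2n}(\C) \times \mathfrak{sp}_{2n}(\C)$.
\end{itemize}
Put $\cN = \mu_H^{-1}(0)$, with its scheme structure.
Let $\cN^\circ \subset \cN$ be the open subset on which all the matrices $A,B$ have full rank.

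\begin{lem}
\label{l:dimension}
We have $\dim \cN = \dim E - \dim \p_H$ and $\dim (\cN \smallsetminus \cN^\circ) \le \dim \cN - 2$.
On $\cN^\circ$, the component of $\mu_G$ in each simple factor of $\g$ has rank $m$ and square zero.
\end{lem}

\begin{proof}
We may assume that $k$ is a field.
If $k = \R$, the stratum on which $A$ and $B$ have ranks $a = p-i$ and $b = q-j$ has dimension
\[
 a(n+p-a) + b(n-a+q-b) = (mn - pq) - \bigl( (n-m)(i+j) + i^2 + ij + j^2 \bigr).
\]
If $k = \C$, the stratum on which $A$ has rank $a = m-i$ has dimension
\[
 a(2n-a) - \frac{a(a-1)}{2} + am = \Bigl( 2mn - \frac{m(m-1)}{2} \Bigr) - i \Bigl( 2(n-m) + \frac{3i+1}{2} \Bigr).
\]
Since $n-m \ge 1$, the first assertion follows.
The second is immediate from the formulas.
\end{proof}

The components of $\mu_H$ thus form a homogeneous regular sequence.
Hence $\C[E]$ is free over $S(\p_H)$, and $\C[E] \cong \C[\cN] \otimes S(\p_H)$ compatibly with $K \times K_H$.
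The next lemma is essentially contained in \cite{lm}; we include the short proof.

\begin{lem}
\label{l:graded}
The functor $\Theta$ is exact on Harish-Chandra modules.
A $K_H$-stable good filtration on $\sigma_\fin$ induces a filtration on $\Theta(\sigma)$ such that
\[
 \gr \Theta(\sigma) = \bigl( \C[E] \otimes_{S(\p_H)} \gr \sigma_\fin \bigr)_{K_H}.
\]
In particular, $\Theta(\sigma) \cong (\C[\cN] \otimes \sigma_\fin)_{K_H}$ as a $K$-module.
\end{lem}

\begin{proof}
The relative Lie algebra homology of $\cS_0(V^n) \otimes \sigma_\fin$ is computed by the complex
\[
 (\wedge^\bullet \p_H \otimes \cS_0(V^n) \otimes \sigma_\fin)_{K_H}.
\]
Give it the tensor product filtration, with $\p_H$ in degree one.
This filtration is exhaustive and bounded below.
The graded complex consists of the $K_H$-coinvariants of a Koszul complex computing $\operatorname{Tor}^{S(\p_H)}_\bullet(\C[E], \gr \sigma_\fin)$, where $\p_H$ acts on one of the two modules with the opposite sign.
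By freeness, it is exact in positive degrees.
Hence the higher homology of the original complex vanishes, and $\gr$ commutes with $H_0$.
\end{proof}

\begin{lem}
\label{l:ext}
If $\rho$ is a small Harish-Chandra module, then $\Ext^i_{U(\g)}(\rho, \Theta(\sigma)) = 0$ for $i = 0,1$.
\end{lem}

\begin{proof}
We may assume that $\rho \ne 0$.
Let $\mathfrak{j} \subset S(\g)$ be the graded ideal of the annihilator of $\rho$.
Its zero set is stable under the complex adjoint group and lies in $\{ d = 0 \}$.
The elements of rank $m$ and square zero in each simple factor form a single orbit.
The function $d$ does not vanish identically on this orbit, as one sees from the element $\diag(1_m,0)$ of $\n^-$.
So the zero set of $\mathfrak{j}$ misses this orbit, and the zero set of $\mathfrak{j} \C[E]$ misses $\cN^\circ$.

By Lemma \ref{l:dimension} and prime avoidance, there are homogeneous elements $t_1,t_2 \in \mathfrak{j} \C[E]$ whose common zeros in $\cN$ have codimension two.
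Together with the components of $\mu_H$, they form a regular sequence.
Hence $\C[E]$ is free over $S(\p_H)[t_1,t_2]$, and
\[
 B = \C[E] \otimes_{S(\p_H)} \gr \sigma_\fin
\]
is free over $\C[t_1,t_2]$.

Choose a good filtration on $\rho$.
For any $\C[E]$-module $B'$, the elements $t_1,t_2$ annihilate $\Ext^i_{S(\g)}(\gr \rho, B')$.
Since $t_1$ is injective on $B$ and $t_2$ is injective on $B/t_1B$, we obtain
\[
 \Hom_{S(\g)}(\gr \rho, B) = \Hom_{S(\g)}(\gr \rho, B/t_1B) = 0.
\]
Therefore $t_1$ is injective on $\Ext^1_{S(\g)}(\gr \rho, B)$, which must then vanish.
By Lemma \ref{l:graded}, $\gr \Theta(\sigma)$ is a direct summand of $B$, so the same vanishing holds for it.

Finally, take a filtered resolution of $\rho$ by free $U(\g)$-modules of finite rank whose graded complex resolves $\gr \rho$.
Applying $\Hom_{U(\g)}(\cdot,\Theta(\sigma))$ gives a complex with an exhaustive filtration, bounded below on each term.
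Its graded complex is exact in degrees $0$ and $1$, and hence so is the complex itself.
\end{proof}

\subsection{Injectivity}

We now prove part (i) of Proposition \ref{p:key}.
Since $\Theta$ is exact and $I$ is functorial, we may assume that $\sigma$ is irreducible.
Note that $I$ is nonzero on $\Theta(\sigma)$, since it is nonzero on $C_c^\infty(X,\sigma)$ and $\cS_0(V^n) \otimes \sigma_\fin$ is dense in $\cS(V^n,\sigma)$.
So (A3) gives the result when $\sigma$ is unitarizable, and we will deform to this case.

By Casselman's subrepresentation theorem for the identity component of $H$ and Frobenius reciprocity, $\sigma$ embeds in a normalized induced representation $\Ind_{P_0}^H(\tau \otimes e^\nu)$.
Here $P_0$ is a minimal parabolic subgroup of the identity component and $\tau$ is unitary.
Put
\[
 \sigma_s = \Ind_{P_0}^H(\tau \otimes e^{(1-s)\nu}) \qquad (s \in \C),
\]
realized on a fixed space $\Sigma$ of functions on $K_H$.
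It suffices to treat $\sigma_0$.
We know the result for $\sigma_1$, which is a finite direct sum of irreducible unitarizable representations.

Taylor expansion at $s=0$ defines a Casselman--Wallach representation $\sigma^{(j)}$ on $\Sigma \otimes \C[s]/(s^j)$, with exact sequences
\[
 0 \longrightarrow \sigma_0 \longrightarrow \sigma^{(j)} \longrightarrow \sigma^{(j-1)} \longrightarrow 0.
\]
Let $D_j$ be the kernel of $I$ on $\Theta(\sigma^{(j)})$.
We must show that $D_1 = 0$.

\begin{lem}
\label{l:bounded}
For each $K$-type $\mu$, the dimension of the $\mu$-isotypic component of $D_j$ is bounded independently of $j$.
\end{lem}

\begin{proof}
By Lemma \ref{l:graded}, the dimension $r$ of $\Theta(\sigma_s)_\mu$ does not depend on $s$, and $\Theta(\sigma^{(j)})_\mu$ has dimension $jr$.
Write $I_s$ for the map $I$ attached to $\sigma_s$.
Since $I_1$ is injective, we can choose vectors $\Phi_a \in \cS_0(V^n)_\mu \otimes \Sigma_\fin$, points $x_b \in X$, and continuous functionals $\lambda_b$ on $\Sigma$ such that the matrix
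\[
 C(s) = \bigl( \lambda_b(I_s(\Phi_a)(x_b)) \bigr)_{1 \le a,b \le r}
\]
is invertible at $s=1$.
Its entries are entire.
Let $j_0$ be the order of $\det C(s)$ at $s=0$.
By the theory of elementary divisors, the endomorphism of $(\C[s]/(s^j))^r$ defined by $C(s)$ has rank at least $jr-j_0$ over $\C$.
It factors through $I(\Theta(\sigma^{(j)})_\mu)$.
Hence $\dim (D_j)_\mu \le j_0$.
\end{proof}

Let $\rho$ be an irreducible Harish-Chandra module which is not small, and write $[\,\cdot : \rho]$ for its multiplicity as a composition factor.
Let $R^{(j)}$ be the quotient of $\cS(V^n,\sigma^{(j)})$ by the kernel of $I$.
This is a Casselman--Wallach representation with Harish-Chandra module $\bar{\Theta}(\sigma^{(j)})$.
The kernel of the natural map $R^{(j)} \to R^{(j-1)}$ carries an injective Kirillov map with values in $\sigma_0$.
By Lemma \ref{l:compare}, it contains $\rho$ at most $[\bar{\Theta}(\sigma_0) : \rho]$ times.
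Thus $[\bar{\Theta}(\sigma^{(j)}) : \rho] \le j [\bar{\Theta}(\sigma_0) : \rho]$, and the exactness of $\Theta$ gives
\[
 [D_j : \rho] \ge j [D_1 : \rho].
\]
By Lemma \ref{l:bounded}, this forces $[D_1 : \rho] = 0$.
Hence $D_1$ is small, and it vanishes by Lemma \ref{l:ext} with $i=0$.

\subsection{Surjectivity}

To prove part (ii), we combine part (i) with Lemma \ref{l:compare} to get an exact sequence
\[
 0 \longrightarrow \Theta(\sigma) \xrightarrow{\ I\ } \bar{\pi} + \bar{\Theta}(\sigma) \longrightarrow \rho \longrightarrow 0
\]
with $\rho$ small.
It splits over $\g$ by Lemma \ref{l:ext}.
The middle term lies in the image of a Kirillov map, so it has no nonzero small submodule.
Hence $\rho = 0$, and Proposition \ref{p:key} is proved.

\section{Proof of Theorem \ref{t:fourier}}

In this section, we show that the Fourier coefficients of top rank define Kirillov maps, and apply Proposition \ref{p:key} one place at a time.

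\subsection{Smooth automorphic forms}

Fix a compact open subgroup of $G(\A_f)$, an ideal of finite codimension in $Z(\g)$, and a real number $r$.
Consider the smooth functions on $G(F) \backslash G(\A)$ which are fixed by the subgroup, are annihilated by the ideal, and have all right derivatives $O(\|g\|^r)$.
By Harish-Chandra's finiteness theorem, they form a Casselman--Wallach representation of $G_\infty$.
We call such a space a \emph{piece} and denote the union of all pieces by $\cA^\infty(G)$.
Its $K$-finite vectors form $\cA(G)$.
We define $\cA^\infty_m \subset \cA^\infty(G)$ and $\cA^\infty(H)$, and their pieces, in the same way.

\subsection{Fourier coefficients of top rank}

Fix $V$ of dimension $m$ and write $\beta = \beta_V$.
The next lemma uses Fourier--Jacobi coefficients in the manner of \cite{ikeda,li3}.

\begin{lem}
\label{l:fj}
For $f \in \cA^\infty_m$, the formula
\[
 f^\sharp(x_V a) = \chi(a)^{-1} f_\beta(a) \qquad (a \in M(\A))
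\]
defines a function on $H(F) \backslash X(\A)$.
It satisfies $(pf)^\sharp = \omega(p) f^\sharp$ for $p \in P(\A)$, and
\[
 (w_v f)^\sharp(x',\cdot) = \cF_v f^\sharp(x',\cdot)
\]
for every place $v$ and every $x' \in X_{n-1}(\A)$.
\end{lem}

\begin{proof}
Let $U$ be the unipotent radical of the standard parabolic subgroup with Levi component $\GL_m \times \Sp_{2n-2m}$.
For $y \in V^{n-m}$, let $u(y) \in M \cap U$ be the element such that $x_V u(y) = (e,y)$.
The restriction map $\varphi \mapsto \varphi(e,\cdot)$ intertwines $\omega$ with a representation $\omega_0$ of $G_{n-m}(\A) \ltimes U(\A)$ on $\cS(V^{n-m}(\A))$.
On $U(\A)$, this is the Schr\"odinger representation in which the center $\Sym_m(\A)$ acts by $b \mapsto \psi(\tr b Q(e))$.
Let $\vartheta$ denote summation over $V^{n-m}(F)$.

Let $f'$ be the Fourier coefficient of $f$ along $\Sym_m$ with respect to this character.
For each $g$, the function $u \mapsto f'(ug)$ is smooth on $U(F) \backslash U(\A)$.
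By the theory of the Heisenberg group \cite{weil,ikeda}, there is a unique Schwartz function $\phi_g$ such that
\[
 f'(ug) = \vartheta(\omega_0(u) \phi_g) \qquad (u \in U(\A)).
\]
Integration over the off-diagonal block of $N$ shows that $\phi_g(0)$ is the sum of the Fourier coefficients of $f$ at $g$ with index $\diag(Q(e),\beta'')$.
Since $f \in \cA^\infty_m$, only $\beta'' = 0$ contributes.
Hence
\begin{equation}
\label{eq:phi}
 \phi_g(y) = f_\beta(u(y) g).
\end{equation}

We claim that
\begin{equation}
\label{eq:jacobi}
 \phi_{g'g} = \omega_0(g') \phi_g \qquad (g' \in G_{n-m}(\A), \ g \in G(\A)).
\end{equation}
The elements $g'$ for which this holds for all $g$ form a closed subgroup.
It contains $\Sp_{2n-2m}(F)$, by the invariance of $f'$ and $\vartheta$ and the uniqueness of $\phi_g$.
It contains $(N \cap G_{n-m})(\A)$ by \eqref{eq:phi}.
So it also contains the opposite unipotent group, and the claim follows since these two unipotent groups topologically generate $G_{n-m}(\A)$.

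The stabilizer of $x_V$ in $\GL_n$ consists of the matrices $\left( \begin{smallmatrix} 1 & 0 \\ C & D \end{smallmatrix} \right)$.
To see that $f^\sharp$ is well defined, we need $f_\beta(ag) = \chi(a) f_\beta(g)$ for $a$ in its inverse image in $M(\A)$.
If $C=0$, this is \eqref{eq:jacobi} evaluated at $0$.
Now take $D=1$.
The matrices $C$ for which the identity holds for all $g$ form a closed subgroup containing the rational matrices.
By the case $C=0$, this subgroup is stable under multiplication by $\A^\times$.
Hence it contains all ad\`elic matrices.

For $h \in H$, let $a_h \in \GL_m \subset \GL_n$ be defined by $h x_V = x_V a_h$.
If $h$ is rational, then $a_h$ is rational and fixes $\beta$, and $\chi(a_h) = 1$.
This gives the $H(F)$-invariance.
The $P(\A)$-equivariance follows from the definition.
Finally, \eqref{eq:phi} says that $(gf)^\sharp(e,y) = \phi_g(y)$.
So the last identity for $x' = (e,0,\dots,0)$ is a special case of \eqref{eq:jacobi}.
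Any other $x'$ is a translate of this one by $\GL_{n-1}(\A)$, whose inverse image commutes with $w_v$.
\end{proof}

For $x \in X(\A)$, define a function on $H(F) \backslash H(\A)$ by
\[
 \kappa_f(x)(h) = f^\sharp(hx).
\]

\begin{lem}
\label{l:global-kirillov}
We have $\kappa_f(x) \in \cA^\infty(H)$.
If the components of $x$ outside a place $v$ are fixed, then $f \mapsto \kappa_f$ is a Kirillov map at $v$.
For $v = \infty$, this means a Kirillov map on each piece of $\cA^\infty_m$ with values in some piece of $\cA^\infty(H)$.
\end{lem}

\begin{proof}
We have $\kappa_f(x_V a)(h) = \chi(a_h a)^{-1} f_\beta(a_h a)$, and $h \mapsto a_h$ is a homomorphism of algebraic groups.
Let $f$ vary in a piece, and fix the finite part of $x$.
Then $\kappa_f(x)$ depends continuously on $f$ in a Fr\'echet space of functions on $H(F) \backslash H(\A)$ with fixed level and fixed exponent of uniform moderate growth.
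Conditions (K1) and (K2) at every place follow from Lemma \ref{l:fj}, since $\cF_v$ commutes with $H$.
By Lemma \ref{l:kernel} and (A1), the values $\kappa_f(x)$ are annihilated by a fixed ideal of finite codimension in $Z_H$, and hence by one in $Z(\h)$.
\end{proof}

\subsection{Local-to-global argument}

Let $S$ be a finite set of places containing $\infty$.
Let $\Theta_S$ be the space obtained from $\cA(H)$ by applying the local functors $\Theta$ for $v \in S$.
The local orbital integrals compose to a map
\[
 I_S : \Theta_S \longrightarrow \{ \text{functions } X(F_S) \to \cA^\infty(H) \}.
\]
It is injective by Proposition \ref{p:key}(i), applied first to the pieces of $\cA^\infty(H)$ and then successively at the finite places in $S$.
We embed $X(F_S)$ in $X(\A)$ by taking $x_V$ as the component outside $S$.

We claim that for each $f \in \cA_m$ there is an element $T_S(f) \in \Theta_S$, necessarily unique, such that
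\begin{equation}
\label{eq:TS}
 I_S(T_S(f)) = \kappa_f|_{X(F_S)}.
\end{equation}
For $S = \{ \infty \}$, this follows from Lemma \ref{l:global-kirillov} and Proposition \ref{p:key}(ii).
Suppose that it holds for $S$, and let $v \notin S$.
For $x_v = x_V a \in X(F_v)$ with $a \in M_v$, put
\[
 \kappa'_f(x_v) = \chi(a)^{-1} T_S(af) \in \Theta_S.
\]
Then $I_S(\kappa'_f(x_v)) = \kappa_f(\cdot,x_v)$.
The map $I_S$ is injective and $H_v$-equivariant, and the Fourier transform at $v$ is a finite sum.
Hence $\kappa'$ is well defined and is a Kirillov map with values in $\Theta_S$.
Proposition \ref{p:key}(ii) now yields $T_{S \cup \{v\}}(f)$, which proves the claim.

Fix $f$.
Choose $S_0$ such that, for $v \notin S_0$, the character $\psi_v$ has conductor $\oo_v$, the lattice $L_v$ is unimodular, and $f$ is fixed by $K_{0,v}$.
For $S \supset S_0$ and $v \notin S$, Lemma \ref{l:spherical} gives
\[
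 T_{S \cup \{v\}}(f) = \1_{L_v^n} \otimes T_S(f).
\]
Hence the elements $T_S(f)$ define an element $T_V(f) \in \Theta_V$.
Let $\sum_i \varphi_i \otimes \xi_i$ be the representative obtained from one of $T_{S_0}(f)$.
Given $g \in G(\A)$, take $S \supset S_0$ so large that $g = g_S k$ with $g_S$ supported in $S$ and $k \in \prod_{v \notin S} K_{0,v}$, and that all $\xi_i$ are fixed by $H_{L_v}$ for $v \notin S$.
Applying \eqref{eq:rigid} to \eqref{eq:TS} at each place of $S$, we obtain
\[
 f_\beta(g) = \kappa_{g_S f}(x_V)(1) = \sum_i \int_{H(F_S)} \omega(g_S) \varphi_{i,S}(h^{-1} x_V) \xi_i(h) \, dh.
\]
For $v \notin S$, the function $h \mapsto \1_{L_v^n}(h^{-1} x_V)$ is the characteristic function of $H_{L_v}$.
So this is \eqref{eq:main}.

The right-hand side of \eqref{eq:main} depends only on the class of $\sum_i \varphi_i \otimes \xi_i$ in $\Theta_V$.
Suppose that it vanishes for all $g$.
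Taking $g \in M(\A)$, we see that $\sum_i \int_{H(\A)} \varphi_i(h^{-1}x) \xi_i(h) \, dh = 0$ for all $x \in X(\A)$.
Taking $x \in H(\A) X(F_S)$ with $S$ large, we get $I_S(\sum_i \varphi_{i,S} \otimes \xi_i) = 0$, so the class is zero.
This proves the uniqueness of $T_V(f)$, and hence the equivariance of $T_V$.

Finally, let $v$ be a finite place such that $\psi_v$ has conductor $\oo_v$ and $f$ is fixed by $K_{0,v}$.
If $T_V(f) \ne 0$, then $V_v$ has a unimodular lattice by Lemma \ref{l:spherical}.
So the discriminant of $V$ is unramified and its Hasse invariant is trivial outside a finite set of places depending only on $f$.
There are only finitely many such $V$, and Theorem \ref{t:fourier} follows.

\section{Proof of Theorem \ref{t:lift}}

In this section, we construct convergent theta lifts with prescribed Fourier coefficients of top rank.
We may assume that $m \ge 1$ and that $\Phi$ is the class of $\varphi \otimes \xi$ with $\varphi$ factorizable.
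Fix a place $v$ of odd residual characteristic such that $\psi_v$ has conductor $\oo_v$, the lattice $L = L_v$ is unimodular, $\varphi_v = \1_{L^n}$, and $\xi$ is fixed by $H_L$.
We also require $\SO(L)$ to be the component at $v$ of the maximal compact subgroup used to define Eisenstein series on $\SO(V)$.
Almost all places have these properties.

\subsection{A Hecke operator}

Let $\varphi_1 \in C_c^\infty(X(F_v))$ be the characteristic function of the set of $n$-tuples which span $L$, and put
\[
 \varphi_v^\natural = \int_{K_{0,v}} \omega(k) \varphi_1 \, dk.
\]
This function is fixed by $K_{0,v} \times H_L$.
By Lemma \ref{l:spherical}, there is an $H_L$-bi-invariant function $z \in C_c^\infty(H_v)$ such that $\varphi_v^\natural = \omega(z^\vee) \1_{L^n}$, where $z^\vee(h) = z(h^{-1})$.
Thus
\begin{equation}
\label{eq:move}
 \varphi_v^\natural \otimes \xi' = \1_{L^n} \otimes z\xi'
\end{equation}
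in the coinvariants, for every $\xi' \in \cA(H)$.
Since $H_v = \SO(V_v) H_L$, we may also regard $z$ as an element of the spherical Hecke algebra of $\SO(V_v)$.

\begin{lem}
\label{l:hecke}
The operator $z$ is injective on the $\SO(L)$-fixed vectors in any unitary representation of $\SO(V_v)$.
\end{lem}

\begin{proof}
Normalize the inner product on $\cS(V_v^n)$ by $\vol(L^n) = 1$, and put
\[
 c(h) = \langle \1_{L^n}, \omega(h) \1_{L^n} \rangle = [L : L \cap hL]^{-n}.
\]
Since $\omega(h) \1_{L^n}$ is fixed by $K_{0,v}$, we have
\[
 (z^\vee * c)(h) = \langle \varphi_v^\natural, \omega(h) \1_{L^n} \rangle = \vol(K_{0,v}) \langle \varphi_1, \omega(h) \1_{L^n} \rangle.
\]
This is a positive multiple of $\1_{H_L}(h)$.
As $c^\vee = c$, the same holds for $c * z$.

Let $q_v$ be the order of the residue field.
Consider the double coset with Cartan parameter $\lambda_1 \ge \lambda_2 \ge \dots \ge 0$, and put $|\lambda| = \sum_i \lambda_i$.
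It has volume $O(q_v^{(m-2)|\lambda|})$, and $c$ takes the value $q_v^{-n|\lambda|}$ on it.
Hence $c$ is integrable.
It therefore acts in every unitary representation, and a multiple of it is a left inverse of $z$ on the fixed vectors.
\end{proof}

We will use Franke's theorem \cite[Theorem 14 and Corollary 1]{franke} in the following form.
The space of automorphic forms on a connected reductive group over $F$ is spanned by the Taylor coefficients, at arbitrary points $\lambda_0$, of functions $p(\lambda) E(\phi,\lambda)$.
Here $E(\phi,\lambda)$ is an Eisenstein series induced from an irreducible unitary representation in the discrete spectrum of a Levi subgroup (possibly the group itself), and $p$ is a polynomial such that the product is holomorphic near $\lambda_0$.

\begin{lem}
\label{l:divisible}
There is an $H_L$-fixed form $\xi' \in \cA(H)$ such that $z\xi' = \xi$.
\end{lem}

\begin{proof}
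We first show that $z$ is surjective on $\cA(\SO(V))^{\SO(L)}$.
This space is spanned by the forms $D(p E(\phi,\cdot))(\lambda_0)$, where $\phi$ is fixed by $\SO(L)$ and $D$ is a differential operator with constant coefficients.
We have $z E(\phi,\lambda) = \zeta(\lambda) E(\phi,\lambda)$ for an entire function $\zeta$, and $\zeta(0) \ne 0$ by Lemma \ref{l:hecke}.
Hence multiplication by $\zeta$ is injective on formal power series at $\lambda_0$.
These form the dual of the space of functionals $u \mapsto Du(\lambda_0)$, so $\zeta$ acts surjectively on this space of functionals.
Thus there is $D'$ such that $D'(\zeta u)(\lambda_0) = Du(\lambda_0)$ for all $u$, and $D'(p E(\phi,\cdot))(\lambda_0)$ is the required preimage.

To pass to $H$, let $\epsilon \in H(F)$ be the reflection in $e_1$, and let $\Delta$ be the compact group of ad\`elic points of $\{ 1, \epsilon \}$.
Then $H(\A) = \SO(V)(\A) \rtimes \Delta$, and $\Delta$ commutes with $z$ since $\epsilon \in H_L$.
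As $\xi$ is $\Delta$-finite, we may assume that it transforms under $\Delta$ by a character $\eta$ with $\eta_v = 1$.
Choose $\xi_0 \in \cA(\SO(V))^{\SO(L)}$ such that $z\xi_0$ is the restriction of $\xi$.
Extend it to $H(\A)$ by $\xi_0(h\delta) = \xi_0(h) \eta(\delta)$.
Then $z\xi_0 = \xi$, and we may take $\xi'(h) = \frac{1}{2} (\xi_0(h) + \xi_0(\epsilon h))$.
\end{proof}

\subsection{Convergence}

Let $\varphi^\natural$ be obtained from $\varphi$ by replacing $\varphi_v$ with $\varphi_v^\natural$.
By \eqref{eq:move} and Lemma \ref{l:divisible}, the tensor $\varphi^\natural \otimes \xi'$ represents $\Phi$.

\begin{lem}
The integral $f = \theta(\varphi^\natural,\xi')$ converges absolutely and is an automorphic form.
\end{lem}

\begin{proof}
The function $\varphi_v^\natural$ is a finite linear combination of $G_v$-translates of $\varphi_1$.
So for convergence and growth, it suffices to consider a function $\varphi'$ whose component at $v$ is $\varphi_1$.
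By strong approximation for $\Sp_{2n}$, we may further assume that $g \in G_\infty$.

Choose a Witt basis of $V$ over $F$.
Let $A \subset H_\infty$ be the group of elements which multiply the hyperbolic pairs by positive real scalars $t_i^{\pm 1}$ and fix the anisotropic kernel, and put $\|a\| = \max \{ 1, t_i^{\pm 1} \}$.
By reduction theory, $H(\A) = H(F) A C$ for a compact set $C$.
For $h = ac$ with $a \in A$ and $c \in C$, the points $x$ contributing to $\theta(g,h;\varphi')$ lie in a fixed lattice $\Lambda \subset V^n(F)$.
They also span $V$, because of the support of $\varphi_1$.
Thus each coordinate function on $V$ is nonzero on some $x_j$, and so
\[
 |a^{-1} x| \gg \|a\|, \qquad |a^{-1} x| \gg \|a\|^{-1} |x|
\]
for a Euclidean norm on $V_\infty^n$.
Fix $B_0$ greater than the rank of $\Lambda$ over $\Z$.
For every $B > B_0$, there is $B'$ such that
\[
 |\theta(g,ac;\varphi')| \ll \|g\|^{B'} \sum_{x \in \Lambda \cap X(F)} |a^{-1}x|^{-B} \ll \|g\|^{B'} \|a\|^{2B_0 - B}.
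\]
Hence the theta function is rapidly decreasing in $h$, and the same holds for all its derivatives.
It follows that the integral converges absolutely and defines a smooth function of moderate growth.
It is $K$-finite because $\varphi^\natural$ is.
It is $Z(\g)$-finite by (A1) and integration by parts.
\end{proof}

The Fourier coefficient of $f$ with index $\beta$ is
\[
 \int_{H(F) \backslash H(\A)} \sum_{x \in V^n(F), \, Q(x) = \beta} \omega(g) \varphi^\natural(h^{-1}x) \xi'(h) \, dh.
\]
The sum is empty if $\beta$ has rank greater than $m$, or if $\beta = \beta_{V'}$ for an $m$-dimensional $V' \not\cong V$.
If $\beta = \beta_V$, it runs over the free orbit $H(F) x_V$, and the integral unfolds to the right-hand side of \eqref{eq:main} for $\varphi^\natural \otimes \xi'$.
Theorem \ref{t:lift} now follows from the uniqueness in Theorem \ref{t:fourier}.

\section{Proof of Corollary \ref{c:classical}}

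In this section, we take $F = \Q$ and the standard character $\psi$, with $\psi_\infty(t) = e^{2\pi\sqrt{-1}t}$.
Then $\mathcal{M}_l(n,m)$ is the space of vectors in $\cA_m$ which are fixed by $K_{0,v}$ for all finite $v$ and transform under $K$ by $\det^l$.
Taking such vectors is an exact functor, so we only need to apply it to each $\Theta_V$.

By Lemma \ref{l:spherical}, the result is zero unless $V$ contains an even unimodular lattice $L$.
In that case, the conditions at the finite places replace $\cA(H)$ by its subspace $\sigma$ of vectors fixed by the stabilizer of $L$ in $H(\A_f)$.
Let $(p,q)$ be the signature of $V$.
Since $p,q < n$, the first fundamental theorem of invariant theory shows that the $\mathrm{SU}(n)$-invariants in $\C[E]$ are generated by the entries of $\mu_H$.
Hence the $\mathrm{SU}(n)$-invariants in $\C[\cN]$ are the constants, on which $K$ acts by $\det^{(p-q)/2}$.
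By Lemma \ref{l:graded}, the $\det^l$-isotypic component of $\Theta(\sigma)$ is $\sigma^{K_H}$ if $p-q = 2l$, and is zero otherwise.
Finally, $\sigma^{K_H}$ is the direct sum of the spaces $\mathcal{M}(L')$ over the classes $L'$ of even unimodular lattices in $V$.
This proves the first assertion.
The second follows because an even unimodular lattice of signature $(p,q)$ exists if and only if $p \equiv q \bmod 8$.

\end{document}
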